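\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\eps}{\varepsilon}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\numberwithin{equation}{section}

\begin{document}
\title{\bf Shortest Paths in the Range of\\ Three-Dimensional Brownian Motion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the graph distance on the range of a three-dimensional random walk has a scaling limit. The limit is a geodesic metric on the Brownian range. It is a deterministic function of the Brownian path and does not depend on the law of the steps.
\end{abstract}

\section{Introduction}

A finite lattice path $X=(X_0,\dots,X_n)$ draws a graph, called its range, with vertices $X_i$ and edges $\{X_i,X_{i+1}\}$. There are two natural ways to remove the loops of $X$. One may erase them in the order in which they are closed, as in \cite{La80}. Or one may remove as much as possible, and keep a shortest path from $X_0$ to $X_n$ in the range. The second operation is governed by the graph distance of the range. Neither operation applies directly to Brownian motion in two or three dimensions, which closes loops in every time interval. In both cases one wants to know whether a continuum version exists, and whether the Brownian path determines it.

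For the first operation, Zhan \cite{Zh} constructed a loop-erasure of plane Brownian motion and asked for a deterministic rule that produces it. In three dimensions the loop-erased walk has a scaling limit \cite{Ko}, which was related to Brownian motion in \cite{SaSh,CLS}. Less is known about the second operation. In dimensions five and higher the graph distance on the range is asymptotically proportional to time \cite{Cr}. In dimension four this holds with a slowly varying correction \cite{CS}. In dimension three macroscopic loops survive, and no exact description is available. The closest earlier work is Burdzy's percolation dimension \cite{Bu} and Shiraishi's recent study \cite{Sh} of that dimension and of the graph distance. To our knowledge, no scaling limit has been obtained.

In this paper we prove that the three-dimensional graph distance converges along the full sequence, and that the limit is a function of the Brownian path. We do not compute its exponent, and we do not treat the plane.

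The proof compares two subsequential limits by improving the best bi-Lipschitz constants between them. This scheme is due to Gwynne and Miller \cite{GM}; see also \cite{MT}. Its main difficulty is to show that a geodesic passes through pieces of a prescribed kind. Here we show that \emph{every} path in the range must do so. We project to a plane and place the projection inside a first passage set of the Gaussian free field, using \cite{ALS1,ALS2}. Level lines then cut the projection along a porous set of arbitrarily small dimension. Above this set, the independent third coordinate creates bottlenecks of the prescribed kind. The free field was used for chemical distances in planar loop soups by Ding and Li \cite{DL}, and the search for small cuts is in the spirit of a question of Werner \cite[Open Problem 4]{MP}.

\section{Graph Distance on the Range of a Random Walk}

Let $S$ be a random walk in $\R^3$ started at $0$. We assume that its steps take finitely many values, have mean $0$ and identity covariance, and generate a lattice. Simple random walk on $\sqrt3\,\Z^3$ is an example. Write $[t]$ for the integer nearest to $t$. For $I=[a,b]$ and $s,t\in I$, let $d_I(s,t)$ be the distance from $S_{[s]}$ to $S_{[t]}$ in the range of $(S_{[a]},\dots,S_{[b]})$. Put $a_n=\EE\, d_{[0,n]}(0,n)$, and let $B$ be a standard Brownian motion in $\R^3$. Our main result is the following.

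\begin{Theorem}\label{main}
There are a measurable map from $B|_{[0,1]}$ to a continuous pseudo-metric $D$ on $[0,1]$, and a number $\beta\in[1,2]$, neither depending on the law of the steps, with the following properties.
\begin{itemize}
\item[(i)] As $n\to\infty$, in law for the uniform topology on $s,t\in[0,1]$,
$$\big(n^{-1/2}S_{[nt]},\ a_n^{-1}d_{[0,n]}(ns,nt)\big)\longrightarrow\big(B_t,\ D(s,t)\big).$$
\item[(ii)] Almost surely, $D(s,t)=0$ if and only if $B_s=B_t$. The resulting metric on $B[0,1]$ is geodesic and induces the Euclidean topology. It is the Gromov--Hausdorff limit in law of the rescaled ranges.
\item[(iii)] The sequence $a_n$ is regularly varying with index $\beta/2$. Applying a fixed orthogonal map to $B$ a.s.\ leaves $D$ unchanged.
\end{itemize}
\end{Theorem}

We first construct subsequential limits. For $I=[a,b]$ put
$$l_I=d_I(a,b),\qquad l^*_I=\max_{J\subset I}l_J,\qquad A(n)=\EE\, l^*_{[0,n]}.$$
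Both $l$ and $l^*$ are subadditive when adjacent intervals are joined, and $d_I(s,t)\le l^*_{[s,t]}$. So $A$ is increasing and subadditive. As the steps are bounded, $c\sqrt n\le A(n)\le n$. Restarting the walk each time $l^*$ reaches $\lceil 2A(n)\rceil$ gives
\begin{equation}\label{tail}
\PP\big[\,l^*_{[0,n]}\ge k\lceil 2A(n)\rceil\,\big]\le 2^{-k}.
\end{equation}
Call $n$ \emph{$C$-regular} if $A(m)\le C(m/n)^{1/4}A(n)$ for $1\le m\le n$. Cut $[0,n]$ into intervals $J$ of length $\delta n\ge1$. Subadditivity gives the first bound below. For $C$-regular $n$, eighth moments and (\ref{tail}) give the second:
\begin{equation}\label{cells}
l^*_{[0,n]}\le\sum_J l_J+2\max_J l^*_J,\qquad \EE\max_J l^*_J\le C'\delta^{1/8}A(n).
\end{equation}

Call an interval \emph{dyadic} if its endpoints are dyadic rationals. Let $n_k\to\infty$ be $C$-regular. Rescale time by $n_k$, space by $\sqrt{n_k}$, and distances by $A(n_k)$. By (\ref{cells}), along a subsequence the walk, the functions $d_J$ for dyadic $J\subset[0,\infty)$, and $l^*$ converge jointly in law to continuous limits $(B,(D_J),L^*)$. We call this a \emph{subsequential limit}. Let $L_J$ be the $D_J$-distance between the endpoints of $J$, and put $\alpha(h)=\EE L^*_{[0,h]}=\lim A(hn_k)/A(n_k)$. We have:
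\begin{itemize}
\item[(P1)] $\alpha$ is increasing and subadditive, and $\alpha(1)=1$. The variables $L^*_{[0,h]}/\alpha(h)$ have uniform exponential tails. Also $L^*_I$ is the supremum of $L_J$ over dyadic $J\subset I$.
\item[(P2)] Dyadic intervals with disjoint interiors carry independent data, where the data of an interval are the increments of $B$ and the functions $D_J$ inside it. Their law is invariant under dyadic time shifts.
\end{itemize}
Rounding does not affect (P2). Indeed, an extra step changes distances by more than $k$ only if it lands on a site visited about $k$ or more steps earlier, which is unlikely by transience. By (P2), the data of such intervals are independent given $B$, and the conditional law for each interval depends only on the increments there. Since $L^*$ is continuous, the usual approximation of stopping times gives the strong Markov property for $(B,L^*)$.

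\begin{Lemma}\label{glue}
Almost surely $D_J(s,t)=0$ whenever $s,t\in J$ and $B_s=B_t$.
\end{Lemma}
{\bf Proof.} The endpoints of $J$ are a.s.\ not double points, and $L^*$ is continuous. So it suffices to prove the following. Let $I_1$ precede $I_2$, and let $I_1',I_2'$ be slightly longer to the right and still disjoint. Consider the event that $S(nI_1)$ and $S(nI_2)$ come within $\eps\sqrt n$ of each other, while $S(nI_1')\cap S(nI_2')=\emptyset$. Its probability should tend to $0$ as $n\to\infty$ and then $\eps\to0$.

The argument is standard; compare \cite{La96b}. Let $u$ run through a grid of mesh $\eps^2n$ in $nI_1$, and consider the $j$ with $\eps^{1/2}\le 2^j/\sqrt n\le\eps^{1/4}$. Call $j$ good for $u$ if $S[u,u+2\cdot4^j]$ stays within $K2^j$ of $S_u$ and
$$\sum_{a,b\in[u+4^j,\,u+2\cdot 4^j]}(1+|S_a-S_b|)^{-1}\le K8^j .$$
These sums are independent and have mean $O(8^j)$. The oscillations of $S$ between successive times $u+2\cdot4^j$ are independent and have Gaussian tails. So for large $K$, the probability that fewer than half of the $j$ are good is at most $\eps^3$. Hence with high probability half of them are good for every $u$.

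Stop the walk at the first time in $nI_2$ when it is within $\eps\sqrt n$ of $S(nI_1)$. With high probability it is then within $\eps^{1/2}\sqrt n$ of some $S_u$. Let $j$ be good for $u$. Count the coincidences of the walk with $S[u+4^j,u+2\cdot4^j]$ between its exits from the balls of radii $2K2^j$ and $4K2^j$ about $S_u$. By the Green function estimates, this count has conditional mean at least $c2^j$ and second moment at most $C4^j$. So each good $j$ produces an intersection with conditional probability at least $c(K)$. As $\eps\to0$, the number of these attempts tends to infinity, and their total duration divided by $n$ tends to $0$ in probability. $\Box$

\begin{Lemma}\label{lower}
Let $h$ be dyadic, and suppose that $[hn_k]$ is $C$-regular for large $k$. There are a power $\delta_0$ of $1/2$ and $c_0,p_0>0$, depending only on $C$, such that $\PP[L_{[0,\delta_0h]}\ge c_0\alpha(h)]\ge p_0$.
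\end{Lemma}
{\bf Proof.} Choose $\delta_0$ with $2C'\delta_0^{1/8}\le1/2$. Then (\ref{cells}) gives $\EE L_{[0,\delta_0h]}\ge\delta_0\alpha(h)/2$. The second moment is $O(\alpha(h)^2)$ by (P1), so the Paley--Zygmund inequality applies. $\Box$

\medskip
We will deduce Theorem \ref{main} from the next theorem.

\begin{Theorem}\label{two}
(a) For some $C$, all large $n$ are $C$-regular.

(b) Take two subsequential limits, possibly of different walks, with the same $B$ and conditionally independent given $B$. Then a.s.\ $D_J=D'_J$ for every dyadic $J$, and $D_J(s,t)>0$ whenever $B_s\ne B_t$.
\end{Theorem}

Indeed, (a) gives tightness along the full sequence. By (b), all subsequential limits have the same law, and $D_J$ is a function of $B$. By (P2) it is a function of $B|_J$. Thus $A(hn)/A(n)\to\alpha(h)$ for dyadic $h$. Since $A$ is monotone, it is regularly varying, and its index $\beta/2$ lies in $[1/2,1]$. Also $a_n/A(n)\to\EE L_{[0,1]}>0$. Put $D=D_{[0,1]}/\EE L_{[0,1]}$. This proves (i). Part (ii) follows from Lemma \ref{glue} and (b), because uniform convergence implies Gromov--Hausdorff convergence, which preserves compact geodesic spaces. For the rest of (iii), apply (b) to $S$ and its image under the orthogonal map.

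\section{Gates}

Write $B=(W,Z)$, where $W$ is planar and $Z$ is the third coordinate. Cut the time axis into \emph{cells} of length $h$. In a \emph{$p$-marking}, the cells are marked independently given $B$. The conditional probability of marking a cell is a fixed function of the increments of $B$ in it, and the unconditional probability is at least $p$. By (P2), an event for the data of a cell defines a marking.

Fix $\kappa\in(0,1/3]$. The \emph{ends} of $J=[s,t]$ are its first and last subintervals $J^-,J^+$ of length $\kappa|J|$. We call $J$ a \emph{gate} of $[a,b]\supset J$ if
$$B[a,s]\cap B[s+\kappa|J|,b]=\emptyset,\qquad B[a,t-\kappa|J|]\cap B[t,b]=\emptyset .$$
A \emph{$\delta$-chain} is a finite sequence of times at which consecutive positions of $B$ are within $\delta$ of each other. Its diameter is that of these positions. It \emph{traverses} $J$ if some run of consecutive terms lies in the interior of $J$ and goes from one end to the other. If $J$ is a gate of $I$ and $\delta$ is small, then every $\delta$-chain in $I$ with terms on both sides of $J$ traverses $J$.

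Chains are used as follows. Realize a subsequential limit as an almost sure limit. Label each edge of a path in the range by $(i+\frac12)/n_k$, where $(S_i,S_{i+1})$ is a step along that edge. For large $k$ the labels form a $\delta$-chain. A run that traverses a dyadic interval $J$ is a path in the range during $n_kJ$. Put $e_J=L^*_{J^-}+L^*_{J^+}$. Measuring length in units of $A(n_k)$, we get
\begin{equation}\label{run}
\text{length of the run}\ \ge\ L_J-e_J-o(1).
\end{equation}
In the other direction,
\begin{equation}\label{up}
D_{J_0}(u,u')\le L_J+e_J\qquad\text{for }J\subset J_0,\ u\in J^-,\ u'\in J^+ .
\end{equation}

We need two estimates of Lawler \cite{La96a}. They involve the intersection exponent $\zeta$, which is at most $1/2$ by \cite{BL}. For independent Brownian motions in $\R^3$ started at distance $1$,
\begin{equation}\label{L1}
cT^{-\zeta}\le\PP\big[B[0,T]\cap B'[0,T]=\emptyset\big]\le CT^{-\zeta},\qquad T\ge1 .
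\end{equation}
If $h=2^{-n}$ and $E_k=\{B[0,(k-1)h]\cap B[kh,1]=\emptyset\}$, then
\begin{equation}\label{L2}
\PP[E_k\cap E_{k'}]\le Ch^{\zeta}(1+|k-k'|)^{-\zeta},\qquad kh,k'h\in[\tfrac14,\tfrac34].
\end{equation}

\begin{Lemma}\label{tails}
Let $B$ be two-sided with $B_0=0$. Let $E$ depend only on the path and marks in $[0,1]$, with $\PP[E]\ge p$. There is $K=K(p,\kappa)$ such that for $R>K+1$, with probability at least $c(p,\kappa,R)>0$, the event $E$ occurs and:
\begin{itemize}
\item[(i)] $[0,1]$ is a gate of $[-1,2]$, and $|W|\le K$ on $[-1,2]$;
\item[(ii)] $-R-1<Z<K$ on $[-1,1]$, $-K<Z<R+1$ on $[0,2]$, $Z_{-1}<-R$, and $Z_2>R$.
\end{itemize}
\end{Lemma}
{\bf Proof.} Choose $K$ and $\delta<1$ so that, with probability at least $1-p/2$, we have $|B|\le K-1$ on $[0,1]$, and the distances from $W_0$ to $W[\kappa,1]$ and from $W_1$ to $W[0,1-\kappa]$ exceed $2\delta$. Require that $W$ stay within $\delta$ of $W_0$ on $[-1,0]$, and within $\delta$ of $W_1$ on $[1,2]$. This gives (i). Given the path and marks in $[0,1]$, this requirement and (ii) hold with probability bounded below. $\Box$

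\medskip
Given $K_1$, say that an interval of length $3u^2$ \emph{climbs} if $Z$ increases over it by an amount in $[u,K_1u]$, and stays above its initial value minus $u$ and below its final value plus $u$.

\begin{Lemma}\label{gate}
Given $p$ and $\kappa$, there are $c,p_1,K_1>0$ such that the following hold for all small $h=2^{-n}$ and all $p$-markings.

(a) Each cell in $[\frac13,\frac23]$ is a marked gate of $[0,1]$ with probability at least $ch^\zeta$.

(b) There is an event $H$, depending only on the increments and marks in $[-1,2]$, with $\PP[H]\ge p_1$. On $H$, the interval $[-1,2]$ climbs and contains a marked cell. This cell is a gate of every union of consecutive climbing intervals of length $3$ of which $[-1,2]$ is one.
\end{Lemma}
{\bf Proof.} (a) Rescale so that the cell is $[0,1]$, and put $T=1/h$. Apply Lemma \ref{tails}, with $R$ large, to the event that the cell is marked. Then $2R\le|B_2-B_{-1}|\le3R$. Moreover $B[0,2]$ lies in the $3K$-neighborhood $V$ of the segment from $0$ to $(0,0,R)$.

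Let $B'$ and $B''$ be the paths of duration $T$ going backward from $B_{-1}$ and forward from $B_2$. By (\ref{L1}) they are disjoint with probability at least $c(R^2/T)^\zeta$. Let $\sigma$ be the hitting time of $V$ by $B'$. Segments are polar, so $\PP[\sigma<\infty]\le\omega(R)$, where $\omega(R)\to0$ as $R\to\infty$. By the Markov property at $\sigma$, the probability that the paths are disjoint and $\sigma\le T/2$ is at most $C\omega(R)(R^2/T)^\zeta$. For $T/2<\sigma\le T$, use (\ref{L1}) on $[0,T/4]$ and then transience, to get the bound $C(R^2/T)^\zeta R/\sqrt T$. The same bounds hold for $B''$ and the segment from $0$ to $(0,0,-R)$.

Fix $R$ large. For large $T$, with conditional probability at least $cT^{-\zeta}$, the path $B'$ avoids $B[0,2]\cup B''$ and the path $B''$ avoids $B[-1,1]$. The cell is then a gate.

(b) By (a), (\ref{L2}) and the second moment method, the event $E$ that $[\frac13,\frac23]$ contains a marked gate of $[0,1]$ has probability bounded below. Let $H$ be the event of Lemma \ref{tails} for this $E$, with $1/3$ in place of $\kappa$ and $R=K+2$. On $H$, the interval $[-1,2]$ climbs with $K_1=2R+2$, and by (i) the marked cell is a gate of $[-1,2]$. Along consecutive climbing intervals, $Z<Z_{-1}+1<-K$ before time $-1$, and $Z>K$ after time $2$. By (ii), the cell remains a gate. $\Box$

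\medskip
\noindent{\bf Proof of Theorem \ref{two}(a).} Call $n=2^i$ a \emph{record} if $2^{-i'/4}A(2^{i'})\le 2^{-i/4}A(2^i)$ for all $i'\le i$. There are infinitely many records, since $A(n)\ge c\sqrt n$, and they are $2$-regular.

Take a subsequential limit along records. Mark a cell $J$ of length $\delta_0$ if $L_J\ge c_0$ and $e_J\le c_0/2$. Since $\EE e_J\le 4\kappa^{1/4}$, Lemma \ref{lower} shows that this is a $(p_0/2)$-marking for small $\kappa$. A path in the range during $[0,Tn_k]$ that joins its endpoints traverses all gates of $[0,T]$, in disjoint runs. So (\ref{run}) and Lemma \ref{gate}(a) give
\begin{equation}\label{growth}
\alpha(T)\ge cT^{1-\zeta}\ge cT^{1/2}
\end{equation}
for large $T=2^i$, with constants that do not depend on the subsequence.

Fix such a $T$ with $cT^{1/2}>T^{1/4}$. Then every large record $n$ has $A(Tn)>T^{1/4}A(n)$, so there is another record in $(n,Tn]$. Hence every large $n$ lies in $[n',Tn']$ for a record $n'$, and is therefore $2T^{1/4}$-regular. $\Box$

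\medskip
Consequently every subsequential limit satisfies, for dyadic $h$ and $0<\delta\le1$,
\begin{equation}\label{unif}
\tfrac12\delta\,\alpha(h)\le\alpha(\delta h)\le C\delta^{1/4}\alpha(h),\qquad \PP[L_{[0,h]}\ge c_0\alpha(h)]\ge p_0 .
\end{equation}

\section{Level Lines of the Free Field}

Let $r_j=64^{-j}$, and let $\Delta(z,r)$ denote an open disc or ball. In this section we work in the plane. Let $X$ be a closed set. A scale $j$ is \emph{$\eps$-porous} at $z$ if some point of $\Delta(z+12r_j,r_j)$ is at distance at least $\eps r_j$ from $X$. A \emph{site} of order $n$ is a pair $(z,n)$ with $z\in r_{2n}\Z^2$, and its disc is $\Delta(z,2r_{2n})$. The site is \emph{$\eps$-porous} if at least half of the scales $j\in[n,2n)$ are $\eps$-porous at $z$.

Fix an open vertical strip $\Pi$. A compact set $X$ is \emph{thin} if there is $\eps>0$ with the following property. For every $\gamma>0$ there is a finite set of $\eps$-porous sites, with $\sum e^{-\gamma n}<\gamma$, such that every continuum in $X$ that meets both sides of $\Pi$ meets one of their discs. This is a Borel property of $X$.

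\begin{Proposition}\label{thin}
Let $X$ be the union of finitely many independent plane Brownian paths of duration $T$, whose starting points have absolutely continuous laws. Then $X$ is a.s.\ thin.
\end{Proposition}

We use the following facts about the Gaussian free field (GFF), whose height gap we denote by $2\lambda$.

\emph{Level lines} \cite{SS,WW}. Let $O$ be a Jordan domain with marked boundary points $x,y$. Take a GFF with boundary values $q$ on the left arc and $p$ on the right arc. Suppose that $q<q'+2\lambda$ and $p>q'$. Then there is a simple curve $\eta$ from $x$ to $y$, determined by the field, such that given $\eta$ the field is a GFF in $O\setminus\eta$, with values $q'$ on the left side of $\eta$ and $q'+2\lambda$ on its right side. The curve is an SLE$_4(\rho_L;\rho_R)$ with force points next to $x$, where
$$\rho_L=(q'-q)/\lambda,\qquad\rho_R=(p-q')/\lambda-2 .$$
It avoids an open boundary arc whose weight is nonnegative.

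\emph{First passage sets} \cite[Theorem 4.3]{ALS1}. Let $\Phi$ be a GFF in a disc $U$, with nonnegative piecewise constant boundary values $u$. There is a unique local set $\A$, connected and containing $\partial U$, such that $\Phi=\nu+\Phi^{\A}$. Here $\nu$ is a positive measure on $\A$, and $\Phi^{\A}$ is conditionally a zero-boundary GFF in $U\setminus\A$. By uniqueness, $\A$ may be built by drawing finitely many successive level lines with nonnegative boundary values, and then taking first passage sets in the remaining components. So $\A$ avoids any such component whose boundary values are $0$. By \cite[Proposition 5.3]{ALS2}, $\A$ has the law of a closed union of clusters which contains a Poisson process of Brownian excursions in $U$. The intensity is the excursion measure weighted by $\frac12u(x)u(y)$, where $x,y$ are the endpoints.

\begin{Lemma}\label{porous}
For every $t$ there is $\eps>0$ with the following property. Let $F$ be a union of finitely many successive level lines, with all boundary values in $[0,t]$. Almost surely, in each compact subset of $U$, every site of large enough order whose disc meets both $F$ and $\A$ is $\eps$-porous for $\A$.
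\end{Lemma}
{\bf Proof.} Fix a site $(z,n)$ and a set $\mathcal J\subset[n,2n)$ of $m=\lceil n/2\rceil$ scales. We bound the probability that the disc of the site meets $F$ and $\A$, and that no scale in $\mathcal J$ is porous.

For a field $\Psi$, let $\Psi_j(w)$ be its average over $\Delta(w,\eps r_j)$. Let $\langle\cdot\rangle_j$ denote the average over $w\in\Delta(z+12r_j,r_j)$. Put
$$\Sigma(\Psi)=\sum_{j\in\mathcal J}\langle\Psi_j\rangle_j,\qquad\Sigma^*(\Psi)=\sum_{j\in\mathcal J}\langle|\Psi_j|\rangle_j .$$
We have $\Sigma(\Psi)=\int\Psi\varphi$ with $\varphi=\sum_j\varphi_j$. Here $\varphi_j\le Cr_j^{-2}$ is a probability density on $\Delta_j:=\Delta(z+12r_j,2r_j)$. For a GFF with Green function $G$, both functionals are Lipschitz for the Dirichlet norm, with constant $(\iint G\varphi\varphi)^{1/2}$.

We use this in the open sets $\bigcup_j\Delta_j$, $U\setminus F$ and $U\setminus\A$. In each of them $\iint G\varphi\varphi\le Cm$. For the first set this follows from scaling. The sets $F$ and $\A$ connect the disc of the site to $\partial U$, so for the other two the Beurling estimate gives $\iint G\varphi_i\varphi_j\le C8^{-|i-j|}$. By Gaussian concentration, each of the following three quantities differs from its conditional mean by more than $Km$ with probability at most $2e^{-cK^2m}$.
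\begin{itemize}
\item Given $\Phi$ outside $\bigcup_j\Delta_j$, the mean of $\Sigma^*(\Phi)$ is at least $cm\sqrt{\log(1/\eps)}$, since $\Phi_j(w)$ has variance at least $c\log(1/\eps)$.
\item Given $F$, the mean of $\Sigma(\Phi)$ is at most $tm$.
\item Given $\A$, the mean of $\Sigma^*(\Phi^{\A})$ is at most $Cm$. Indeed each $w$ is within $\eps r_j$ of $\A$, so $\Phi^{\A}_j(w)$ has bounded variance.
\end{itemize}
Since $\nu\ge0$, we have $\Sigma^*(\Phi)\le\Sigma(\Phi)+2\Sigma^*(\Phi^{\A})$. If $c\sqrt{\log(1/\eps)}>t+2C+4K$, one of the three deviations must therefore occur. There are at most $2^n$ sets $\mathcal J$ and $C2^{24n}$ sites of order $n$. Take $K$ large and apply the Borel--Cantelli lemma. $\Box$

\begin{Lemma}\label{dim}
Let $O$ be a bounded Jordan domain, and let $\eta$ be an SLE$_4(-\theta;\rho)$ in $O$, with $0<\theta<1/10$ and $-2<\rho<0$. Then a.s.\ $\eta$ meets the left arc in a set of Hausdorff dimension at most $6\theta$.
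\end{Lemma}
{\bf Proof.} Map to the upper half-plane and reflect, so that the arc becomes $(0,\infty)$. We first prove a one-point estimate by a variant of the martingale argument in \cite{MW}. Let $g_t$ be the Loewner maps, $\xi_t$ the driving function, and $V_t$ the force point of weight $-\theta$. For $x>0$, until $x$ is swallowed, put
$$X=g_t(x)-\xi_t,\qquad Q=\frac{g_t(x)-V_t}{X}\in(0,1],\qquad\Upsilon=\frac{g_t(x)-V_t}{g_t'(x)} .$$
It\^o's formula gives
$$d\log\Upsilon=-\frac{2Q\,dt}{X^2(1-Q)},\qquad d\log Q=\frac2X\,dw-\frac{(2-\theta)\,dt}{X^2(1-Q)}-dC_t .$$
Here $w$ is a Brownian motion, and $C_t$ is increasing because $\rho<0$. With $\sigma=1-\theta$, the drift of $\Upsilon^{-\sigma^2}(\theta/2+Q^\sigma)$ is at most
$$\Upsilon^{-\sigma^2}\,\frac{\sigma^2\theta Q-\sigma\theta Q^\sigma}{X^2(1-Q)}\le0 .$$
If $\eta$ hits $[x-\delta,x)$, then $\Upsilon\le\delta$ at that time, since $g_t'$ increases to the right of the hull. The maximal inequality bounds the probability of this by $C(\delta/x)^{\sigma^2}$. So the set $Y=\eta\cap(0,\infty)$ meets an interval $I$ with probability at most $C|I|^{1-2\theta}$, uniformly on compact subsets of $(0,\infty)$.

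Let $f$ be the map back to $O$. For an interval $I$ of the grid $2^{-k}\Z$, let $d_I$ be the diameter of $f(I\times[2^{-k},2^{1-k}])$. By Koebe's theorem and the finite area of $O$, we have $\sum_Id_I^2\le C$. So at most $C2^{2k/3}$ intervals have $d_I>2^{-k/3}$. Since $1-2\theta>2/3$, a.s.\ for large $k$ none of those in a given compact set meets $Y$. Summing along vertical segments, we see that $f(Y\cap I)$ has diameter at most $C2^{-k/3}$. The expected number of intervals that meet $Y$ is at most $C2^{2\theta k}$. The lemma follows. $\Box$

\medskip
\noindent{\bf Proof of Proposition \ref{thin}.} Let $U$ be a large disc centered on the midline of $\Pi$, with bottom and top points $x_0,y_0$. For $b>2\lambda$, give $\Phi$ the boundary values $b-2\lambda$ on the left arc and $b+2\lambda$ on the right arc. Draw the level line from $x_0$ to $y_0$ with $q'=b$. To its left, draw the one with $q'=b-2\lambda$. They bound a Jordan domain $O_0$ with constant boundary value $b$.

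The law of $O_0$ does not depend on $b$, and the event $\{\overline{O_0}\subset\Pi\}$ has probability $p_*>0$. Indeed, for the corresponding field in $U\cap\Pi$ both curves avoid the vertical sides, and away from these sides the two fields have equivalent laws \cite[Section 3]{MS}. We claim that, on this event, a.s.\ every compact $X\subset\A\cap U$ is thin.

Let $\eps$ be given by Lemma \ref{porous} for $t=b+2\lambda$. Given $\gamma$, choose $\theta<\min(1/10,\gamma/60)$ such that $v=\theta\lambda$ divides $b$. We build a tree of Jordan domains. Each has two marked points, and boundary values $q\le p\le q+v$ on its two arcs. The root is $(O_0,x_0,y_0)$. A domain with $p=q=0$ is a leaf. In any other domain $O$, order the marked points so that $q$ is on the left, and draw the level line $\eta$ with $q'=\max(q-v,0)$. Then $\rho_L\in\{-\theta,0\}$ and $-2<\rho_R<0$.

Let $Y(O)$ be the intersection of $\eta$ with the closed left arc. Each gap of $Y(O)$ in this arc bounds, together with a subarc of $\eta$, a child of $O$. Its marked points are the endpoints of the gap, and its values are $q'$ and $q$. The successive pairs of values are
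$$(b,b),\ (b-v,b),\ (b-2v,b-v),\ \dots,\ (0,v),\ (0,0),$$
so the tree has finite depth.

For a leaf $O$, let $\Lambda(O)$ be a crosscut joining its marked points. For any other $O$, let $\Lambda(O)$ be the union of $Y(O)$ and the sets $\Lambda(O')$ of its children. By induction $\Lambda(O)$ is connected. Indeed, consider a splitting into two nonempty relatively closed sets. Each $\Lambda(O')$ lies in one part, so both parts meet the compact set $Y(O)$. Some gap then has its endpoints in different parts, which is impossible.

Thus $\Lambda=\Lambda(O_0)$ is a connected subset of $\Pi$ that contains $x_0$ and $y_0$. A continuum in $X$ that meets both sides of $\Pi$, together with two horizontal rays outside $\Pi$, separates $x_0$ from $y_0$. So it meets $\Lambda$.

Leaves avoid $\A$, so $\Lambda\cap\A$ lies in the countably many sets $Y(O)$. By Lemma \ref{dim} it has dimension at most $6\theta<\gamma/(12\log2)$. Apply Lemma \ref{porous} to the level lines of each domain and its ancestors. For every point of $\Lambda\cap\A\cap U$, the nearest site of order $n$ is $\eps$-porous for all large $n$. Split the set into countably many parts according to how large $n$ must be, and recall that $r_{2n}=2^{-12n}$. We can then cover it by discs of $\eps$-porous sites with $\sum e^{-\gamma n}<\gamma$. The continua in $X$ that meet both sides of $\Pi$ form a compact family in the Hausdorff metric. So finitely many of these open discs suffice. This proves the claim.

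Now suppose that $N$ paths fail to be thin with positive probability. Choose $U$ so that this happens with all of them inside $U$. Under the excursion measure, the segment of an excursion during $[1,1+T]$ has a law equivalent to Brownian motion with Lebesgue starting point, restricted to staying in $U$. So a set of $N$-tuples of excursions of positive measure contains a compact subset of $U$ that is not thin. As $b\to\infty$, the Poisson process inside $\A$ contains such a tuple with probability tending to $1$. This contradicts the claim, since $p_*$ does not depend on $b$. $\Box$

\section{Blocked Scales}

Fix a point $z$ in the plane or in space. A \emph{visit} of a path to scale $j$ begins when the path hits $\{4r_j\le|x-z|\le32r_j\}$, and ends at the next exit from $\{2r_j<|x-z|<64r_j\}$. Successive visits are defined in the usual way. Visits to different scales occupy disjoint time intervals. The \emph{core} of scale $j$ is $\{8r_j\le|x-z|\le16r_j\}$.

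In the next proposition, a chain may use times from several paths.

\begin{Proposition}\label{block}
Take $N$ independent Brownian paths in $\R^3$ of duration $T$. Assume that the projections of their starting points to the coordinate planes have absolutely continuous laws. Given $p,\kappa,\varrho>0$, there is $h_0>0$ with the following property. For every power $h\le h_0$ of $1/2$, all positions of the $N$ time grids, and every $p$-marking, with probability at least $1-\varrho$ there is $\delta>0$ such that every $\delta$-chain of diameter at least $1$ traverses a marked cell.
\end{Proposition}
{\bf Proof.} \emph{Step 1: reduction to one site.} Such a chain varies by more than $1/2$ in some coordinate, and the paths are bounded with high probability. By symmetry it suffices to treat chains whose planar projection crosses a fixed strip of width $1/8$. Let $W$ denote the collection of planar paths, and $X$ their union. By Proposition \ref{thin} we can fix $\eps$ such that, with high probability, $X$ is thin with this $\eps$.

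Call a scale \emph{closed} at $z$ if, for some $\delta>0$, every $\delta$-chain whose projection crosses the core traverses a marked cell. We will find $c>0$ and $n_0$ with the following property. For each $n_1$, if $h$ is small enough, then outside a $W$-measurable event of small probability,
\begin{equation}\label{site}
\PP[\text{no scale in $[n,2n)$ is closed at $z$}\mid W]\le e^{-cn}
\end{equation}
for all $\eps$-porous sites with $n_0\le n\le n_1$ in a given bounded region.

This suffices. Take $\gamma<c$ very small, and choose the finite set of sites in the definition of thinness as a function of $X$. All their orders are large, and with high probability they are at most a constant $n_1$. By (\ref{site}), each of them has a closed scale, except with conditional probability $\gamma$. For small $\delta$, the projection of every $\delta$-chain that crosses the strip meets the disc of one of these sites. Otherwise a Hausdorff limit would be a continuum in $X$ that avoids the discs. The chain then crosses the cores of all scales of that site.

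\emph{Step 2: the planar paths.} Fix a site $(z,n)$ and consider the visits of the planar paths, taking the paths one after another. A visit in progress at time $T$ is continued to its end. Call a visit to scale $j$ \emph{dense} if it comes closer than $\eps r_j$ to every point of $\Delta(z+12r_j,r_j)$. Given the past, this has probability at least $c(\eps)>0$. Choose $K_0$ so that
$$2^n(1-c(\eps))^{K_0n/8}\le2^{-30n}.$$
Except with probability $2^{-30n}$, fewer than $n/8$ scales have more than $K_0$ visits with none of the first $K_0$ dense.

Let $l$ be a large integer and $Q=2^l$. At scale $j$, group the cells into \emph{pieces} of length $\tau=3\cdot4^{-l}r_j^2$. If $h$ is small, then for all $j<2n_1$ Lemma \ref{gate}(b), rescaled, attaches an event $H$ to each piece. Call a piece \emph{promising} if $\PP[H\mid W]\ge p_1/2$. This depends only on the planar increments in the piece, and has probability at least $p_1/2$. Call a visit \emph{tame} if:
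\begin{itemize}
\item its duration is at most $Kr_j^2$;
\item $W$ oscillates by at most $r_j$ over each subinterval of length at most $(Q+2)\tau$;
\item among any $Q$ consecutive pieces contained in it, one is promising.
\end{itemize}
Choose $K$ and then $l$ large. Given the past, a visit then fails to be tame with probability at most $\varrho'$, where $2^{K_0n}(\varrho')^{n/8}\le2^{-30n}$. These choices do not depend on $h$. Except with probability $2^{-30n}$, fewer than $n/8$ scales have a visit that is not tame among their first $K_0$.

There are at most $C2^{24n}$ sites of order $n$ in the region. So for large $n_0$ these exceptional events have small total probability. Discard the at most $2N$ scales for which a path starts or ends in $\{2r_j<|x-z|<64r_j\}$. A remaining porous scale has no dense visit. Hence a porous site has at least $n/5$ remaining scales with at most $K_0$ visits, all of them tame.

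\emph{Step 3: the third coordinate.} Condition on $W$ and consider a visit to one of these scales. Let $I_0,\dots,I_k$ be the pieces contained in it. By tameness, all its times in the core belong to $I_1\cup\dots\cup I_k$. Let $Z_*$ be the height at the end of $I_0$. If $I_1,\dots,I_k$ all climb, then $|Z-Z_*|\le K_2r_j$ on them, for a constant $K_2$. Say that the visit \emph{succeeds} if:
\begin{itemize}
\item $I_1,\dots,I_k$ climb, and $H$ occurs on each of them that is promising;
\item $Z_*$ differs by more than $2K_2r_j$ from the values $Z_*$ of the earlier visits to this scale.
\end{itemize}
The last condition excludes a set of length at most $4K_0K_2r_j$ for the Gaussian increment over $I_0$. The conditions on $I_1,\dots,I_k$ are independent given $W$, and $k$ is bounded. So, given $W$ and everything before the visit, it succeeds with probability at least a constant $p_2>0$. The successes therefore dominate independent Bernoulli variables. The probability that each of the $n/5$ scales has an unsuccessful visit is at most $(1-p_2^{K_0})^{n/5}=:e^{-cn}$.

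Suppose that all visits to a scale succeed. In the core they lie at disjoint ranges of heights. So for small $\delta$, a $\delta$-chain that crosses the core does so within $I_1\cup\dots\cup I_k$ for a single visit. Two of its terms have planar distance greater than $r_j$. By tameness there is a promising piece between these two times. By Lemma \ref{gate}(b), this piece contains a marked gate of $I_1\cup\dots\cup I_k$, which the chain must traverse. The scale is closed, and (\ref{site}) follows. $\Box$

\medskip
We return to a single Brownian motion in $\R^3$, with two subsequential limits as in Theorem \ref{two}(b). Primes refer to the second limit. At scale $j$ we use cells of length $hr_j^2$. They are marked according to an event for the data of the two limits in the cell, and this event may depend on $j$. Call scale $j$ \emph{blocked} at $z$ if, for some $\delta>0$, every $\delta$-chain in the core with diameter at least $r_j$ traverses a marked cell contained in a visit.

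\begin{Proposition}\label{scales}
Given $p$ and $\kappa$, there are $K$ and a power $h$ of $1/2$ with the following property. Let $\mathcal S\subset[m,2m)$ have at least $m/2$ elements, and let each $j\in\mathcal S$ carry a $p$-marking. With probability tending to $1$ as $m\to\infty$, for every $z\in r_{2m}\Z^3$ with $|z|\le m$ there is $j\in\mathcal S$ such that:
\begin{itemize}
\item[(i)] scale $j$ is blocked at $z$;
\item[(ii)] the times at which $B\in\Delta(z,64r_j)$ are covered by finitely many intervals $I$ with $\sum L^*_I\le K\alpha(r_j^2)$ and $\sum L'^*_I\le K\alpha'(r_j^2)$.
\end{itemize}
\end{Proposition}
{\bf Proof.} There are $O(m^32^{36m})$ points $z$. So it suffices to bound the probability of failure at one of them by $Ce^{-30m}$.

Consider the spheres about $z$ whose radii are powers of $2$ between $r_{2m}$ and $64r_m$. A \emph{step} of radius $\rho$ runs from a hit of the sphere of radius $\rho$ until the distance to $z$ doubles or halves. For the smallest sphere it runs until the distance doubles. If $B$ starts inside the largest sphere, its initial segment up to the first sphere is also a step, whose radius is that of the smallest sphere enclosing the origin. In $\R^3$ the distance doubles before it halves with probability $2/3$. So for large $K_0$, there are at most $K_0m$ steps except with probability $e^{-30m}$.

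The duration of a step of radius $\rho$ has exponential tails on the scale $\rho^2$. By subadditivity, (P1) and the strong Markov property, $L^*_{\rm step}/\alpha(\rho^2)$ has uniform exponential tails given the past. Hence the sum of these ratios over all steps is at most $K_1m$, except with probability $2e^{-30m}$. Let $U_j$ be the sum of $L^*_{\rm step}/\alpha(r_j^2)$ over steps of radius at most $64r_j$. These steps cover the times in (ii). By (\ref{unif}), $\sum_jU_j\le CK_1m$. The same holds for the second limit. So for large $K$, (ii) fails for fewer than $m/10$ scales.

For (i), remove from $\mathcal S$ the scale, if any, with $2r_j<|z|<64r_j$. Every visit to a remaining scale begins with a new step, so there are at most $K_0m$ visits. Before a visit to scale $j$, the path passes through a sphere of radius $2r_j$ or $64r_j$. Rescale so that $r_j=1$. From such a sphere, the time $t$ and place at which the visit begins have joint density at most $C(1+t)^{-3/2}$, by the gradient estimate for the heat kernel. So, given the past, the law of the starting point and of the starting time modulo $h$ is at most $C$ times the uniform law. Here $C$ does not depend on $h$.

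Call a marked visit with such a uniform start a \emph{reference visit}. Fix the list of scales of the successive visits, of length $k\le K_0m$. On the event that this list occurs, the strong Markov property and (P2) bound the joint law of the marked visits by $C^k$ times the law of independent reference visits. Consecutive entries of the list are equal or adjacent in $\mathcal S$, so there are at most $m3^{K_0m+1}$ lists.

Let $\varrho>0$. If $h$ is small, then any number $N\le12K_0$ of independent reference visits make a scale blocked with probability at least $1-\varrho$. To see this, extend them to a large fixed duration and apply Proposition \ref{block}. With high probability all cells have diameter less than $1$, so a cell traversed in the core lies within a visit.

If $m/6$ scales of $\mathcal S$ are not blocked, then at least $m/12$ of them have at most $12K_0$ visits. The probability of this, with at most $K_0m$ visits in total, is at most
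$$m3^{K_0m+1}C^{K_0m}2^m\varrho^{m/12}.$$
This is less than $e^{-30m}$ for small $\varrho$. Since $m/6+m/10+1<m/2$ for large $m$, some $j\in\mathcal S$ satisfies both (i) and (ii). $\Box$

\section{Comparison of Two Limits}

We now prove Theorem \ref{two}(b). We may realize on one probability space both limits and walks converging a.s.\ to each of them. Fix a dyadic interval $J_0$, and write $D=D_{J_0}$ and $D'=D'_{J_0}$. All constants below are independent of $J_0$ and $m$.

Let $s,t\in J_0$. Take a shortest path from $S_{[n_ks]}$ to $S_{[n_kt]}$ in the range of the first walk during $n_kJ_0$. Label its edges as in Section 3, and add $s$ and $t$ as the first and last labels. As $k\to\infty$, the part of the path between labels $u$ and $u'$ has length $D(u,u')+o(1)$, uniformly.

On the event of Proposition \ref{scales}, with $m$ large, cut this path into \emph{legs}. From the current label $u$, take the grid point $z$ nearest to $B_u$ and its scale $j$. Follow the path until the position at a label first leaves $\Delta(z,32r_j)$. Only finitely many pairs $(z,j)$ are involved, so a single $\delta$ serves for all of them. Every leg except the last crosses the core, and so traverses a marked cell. This cell lies in $J_0$, since the endpoints of $J_0$ are grid times for large $m$.

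All labels of a leg lie in the intervals of Proposition \ref{scales}(ii). Intersect these intervals with $J_0$. If $\delta$ is small, two of them that contain consecutive labels have intersecting images under $B$. By Lemma \ref{glue}, the first and last labels of a leg therefore satisfy
\begin{equation}\label{leg}
D(u,u')\le K\alpha(r_j^2),\qquad D'(u,u')\le K\alpha'(r_j^2).
\end{equation}
In particular, the contribution of the last leg vanishes as $m\to\infty$.

\begin{Lemma}\label{bilip}
There are constants $0<c_*\le C_*<\infty$ such that a.s.\ $c_*D_J\le D'_J\le C_*D_J$ for all dyadic $J$. Moreover, $D_J(s,t)>0$ whenever $B_s\ne B_t$.
\end{Lemma}
{\bf Proof.} Mark a cell $J$ if $L_J\ge c_0\alpha(|J|)$ and $e_J\le c_0\alpha(|J|)/2$. By (\ref{unif}), this is a $(p_0/2)$-marking for small $\kappa$. By (\ref{run}) and (\ref{unif}), each leg except the last has length at least $c\,\alpha(r_j^2)-o(1)$. So for fixed $m$ the number of legs stays bounded as $k\to\infty$. If $B_s\ne B_t$ and $m$ is large, there is more than one leg. This proves the second assertion.

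Let $\mu_m$ be a median of $\alpha'(r_j^2)/\alpha(r_j^2)$ over $j\in[m,2m)$. Let $\mathcal S$ be the set of $j$ for which this ratio is at most $\mu_m$. Sum (\ref{leg}) over the legs and let $k\to\infty$. With probability tending to $1$ as $m\to\infty$,
$$D'\le C\mu_mD+K\alpha'(r_m^2)\qquad\text{on }J_0\times J_0 .$$
Exchanging the limits gives $D\le C\mu_m^{-1}D'+K\alpha(r_m^2)$. Neither $D$ nor $D'$ vanishes identically, so $\mu_m$ stays away from $0$ and $\infty$. Let $m\to\infty$ along a subsequence on which $\mu_m$ converges. $\Box$

\medskip
Let $c_*$ and $C_*$ be the best constants in Lemma \ref{bilip}. By (P1), $c_*\alpha\le\alpha'\le C_*\alpha$. Suppose that $c_*<C_*$, and put $\mu=(c_*+C_*)/2$. Choose $\eps\in(0,\min(1,\mu)/2)$ so that
$$\mu_1:=\frac{\mu+\eps}{1-\eps}<C_*,\qquad\frac{1+\eps}{\mu-\eps}<\frac1{c_*}.$$
By (\ref{unif}) we can choose $\kappa$ such that, for every dyadic $J$, the event
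$$G_J=\{L_J\ge c_0\alpha(|J|),\quad e_J+e'_J\le\eps L_J\}$$
has probability at least $p_0/2$. Take $K$ and $h$ from Proposition \ref{scales} for $p=p_0/4$. At each scale, one of the events
$$G_J\cap\{L'_J\le\mu L_J\},\qquad G_J\cap\{L'_J>\mu L_J\}$$
has probability at least $p_0/4$. For infinitely many $m$, the same one does so for at least half of the scales in $[m,2m)$. Let $\mathcal S$ be the set of these scales, and mark cells by that event.

Suppose first that it is the first event. Consider a leg other than the last. Let $y$ be its length, and let $x$ be the length of its run through a marked cell $J$. By (\ref{run}), (\ref{unif}) and (\ref{leg}),
$$x\ge(1-\eps)L_J-o(1),\qquad x\ge c_1y-o(1),$$
where $c_1>0$ is a constant. By (\ref{up}), the $D'$-distance between the first and last labels of the run is at most
$$(\mu+\eps)L_J\le\mu_1x+o(1).$$
On the two remaining parts of the leg we use $D'\le C_*D$. The $D'$-distance across the leg is thus at most
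$$C_*(y-x)+\mu_1x+o(1)\le\big(C_*-c_1(C_*-\mu_1)\big)y+o(1).$$
Sum over the legs, let $k\to\infty$, and then let $m\to\infty$. We obtain a.s.
$$D'\le\big(C_*-c_1(C_*-\mu_1)\big)D$$
for every $J_0$. This contradicts the choice of $C_*$.

If it is the second event, use shortest paths of the second walk. A run through a marked cell now has length at least $(1-\eps/\mu)L'_J-o(1)$, and $L'_J\ge(\mu c_0/C_*)\,\alpha'(|J|)$. The $D$-distance across the run is at most $(1+\eps)L'_J/\mu$. The same computation improves the constant $1/c_*$ in $D\le D'/c_*$, which is again a contradiction.

Hence $c_*=C_*$. Since $\alpha(1)=\alpha'(1)=1$, the common value is $1$. This proves Theorem \ref{two}, and with it Theorem \ref{main}. $\Box$

\section{Some Remarks}
\begin{itemize}
\item The limit is self-similar. Let $\widetilde B_t=T^{-1/2}B_{Tt}$, with $T$ dyadic. Comparing the limits along $n$ and $Tn$ gives
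$$D^{B}_{[0,T]}(Ts,Tt)=T^{\beta/2}D^{\widetilde B}_{[0,1]}(s,t).$$
\item By (\ref{growth}), $\beta\ge2-2\zeta$. The loop-erasure of the walk is a path in its range, so $\beta$ is at most the growth exponent of the three-dimensional loop-erased walk. We do not know the value of $\beta$.
\item Theorem \ref{main} shows that distances converge. The shortest paths themselves would converge if the $D$-geodesic from $B_0$ to $B_1$ were unique, which we have not proved.
\item The argument needs the third coordinate in Proposition \ref{block} and transience in Proposition \ref{scales}. It does not decide whether the percolation dimension of plane Brownian motion equals $1$.
\item Proposition \ref{block} holds for arbitrary markings, so it may also help with the effective resistance of the range. That would be the next step toward a scaling limit for the random walk on the range in dimension three.
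\end{itemize}

\end{document}
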